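# Dimension and smoothness as linear invariants of spaces of smooth functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Banach spaces $C^k(\mathbb T^n)$, $k\ge1$, $n\ge2$, are pairwise non-isomorphic, and that the Lipschitz-free space $\mathcal F(\mathbb R^n)$ does not embed linearly into $\mathcal F(\mathbb R^m)$ when $m<n$. Both facts follow from a theorem on spaces generated by collections of differential operators. We also prove that $\mathcal F(\mathbb R^3)$ contains all finite-dimensional normed spaces uniformly complemented. Consequently it has no finite cotype, and the spaces $\mathrm{Lip}_0(\mathbb R^n)$, $n\ge3$, are all isomorphic.

## 1. Introduction

### Previous results

Grothendieck announced, and Henkin [He] proved, that $C^k(\mathbb T^n)$ is not isomorphic to a $C(K)$ space for $k\ge1$, $n\ge2$. Kislyakov [Ki] showed that it is not a quotient of one. Kislyakov, Maksimov and Stolyarov [KMS] extended the non-isomorphism to spaces generated by any collection of differential operators with two independent senior parts. Tselishchev [Ts] proved that these spaces have no local unconditional structure and are not quotients of $C(K)$.

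These results separate several variables from one variable. They do not separate $C^1(\mathbb T^2)$ from $C^1(\mathbb T^3)$ or from $C^2(\mathbb T^2)$. The dependence on the dimension is a problem going back to Banach; see [ANN].

The situation is the same for $\mathcal F(\mathbb R^n)$, the canonical predual of $\mathrm{Lip}_0(\mathbb R^n)$. Naor and Schechtman [NS] proved that $\mathcal F(\mathbb R^2)$ does not embed into $\mathcal F(\mathbb R)=L^1$. Kania and Kąkol [KK] proved that it does not embed into $\mathcal F(\mathbb R\times\mathbb Z)$. The isomorphism problem for $\mathcal F(\mathbb R^n)$ and $\mathcal F(\mathbb R^m)$, $n>m\ge2$, is listed as open in [Ma] and in [A1], where it is called "perhaps the most important one in Lipschitz-free space theory". For the corresponding problem on $\mathrm{Lip}_0(\mathbb R^n)$, see [A2].

Bourgain [B2] proved that $\mathcal F(\ell_1)$ has no finite cotype and asked about $\mathcal F(\mathbb R^2)$. Andoni, Naor and Neiman [ANN] pose the question for every $\mathbb R^n$, and prove a snowflake version of universality for the Wasserstein spaces $\mathcal P_p(\mathbb R^3)$, $p>1$. Finite cotype is known for free spaces over diamond graphs [DKOS] and over snowflakes [CL].

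### New results

Let $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ and $e_\xi(x)=e^{2\pi i\xi\cdot x}$. Let $\mathcal T=(T_1,\dots,T_J)$ be constant coefficient differential operators with symbol $P$, so that $\mathcal Te_\xi=P(\xi)e_\xi$. As in [KMS, Ts], $C^{\mathcal T}$ is the closed span of the functions $P(\xi)e_\xi$ in $C(\mathbb T^n;\mathbb C^J)$. Let $\mathcal F^{\mathcal T}\subset (C^{\mathcal T})^*$ be the closure of the functionals $G\mapsto\int g\cdot G$, $g\in L^1(\mathbb T^n;\mathbb C^J)$.

Fix a pattern of homogeneity: a vector $a\in(0,\infty)^n$ with $a\cdot\alpha\le1$ for every monomial $\xi^\alpha$ in $P$. The *senior symbol* $\Pi$ is the sum of the terms with $a\cdot\alpha=1$. We assume $\Pi\not\equiv0$, and call $\mathcal T$ *elliptic* if $\Pi(v)\ne0$ for all real $v\neq0$. Define:

- $r(\mathcal T)=\dim\operatorname{span}\Pi(\mathbb R^n)$, the number of linearly independent senior parts;
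- $d(\mathcal T)$, the maximal real rank of the differential of the map $v\mapsto[\Pi(v)]\in\mathbb{CP}^{J-1}$.

**Theorem 1.** *Let $\mathcal T$ be any collection on $\mathbb T^n$ and $\mathcal S$ an elliptic collection on $\mathbb T^m$, each with its own pattern. Suppose that $\mathcal F^{\mathcal T}$ embeds isomorphically into $(C^{\mathcal S})^*$. This holds, for example, if $C^{\mathcal T}$ is isomorphic to a quotient of $C^{\mathcal S}$. Then:*

*(a) $r(\mathcal T)\le r(\mathcal S)$.*

*(b) If $r(\mathcal T)=r(\mathcal S)$ and the pattern of $\mathcal S$ is $(1/l,\dots,1/l)$, then $d(\mathcal T)\le d(\mathcal S)$.*

The case $r(\mathcal S)=1$ is the result of [Ts] on quotients of $C(K)$.

**Corollary 2.**

*(a) Let $k,l\ge1$ and $n,m\ge2$. If each of $C^k(\mathbb T^n)$ and $C^l(\mathbb T^m)$ is isomorphic to a quotient of the other, then $(k,n)=(l,m)$. The same holds for cubes.*

*(b) $\mathcal F(\mathbb R^n)$ embeds isomorphically into $\mathcal F(\mathbb R^m)$ if and only if $n\le m$.*

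The second theorem shows that, from dimension three on, finite-dimensional subspaces cannot detect the dimension.

**Theorem 3.** *Let $E$ be a finite-dimensional real normed space and $\varepsilon>0$. There are a compactly supported $(1+\varepsilon)$-Lipschitz map $u:\mathbb R^3\to E$ and a finitely supported $E^*$-valued measure $\mu$ on $\mathbb R^3$ such that*
$$\mu(\phi\circ u)=\phi\quad(\phi\in E^*),\qquad \|\mu(U)\|\le(1+\varepsilon)\operatorname{Lip}(U)\quad(U:\mathbb R^3\to\mathbb R).$$

Here $\mu(U)=\int U\,d\mu$. The maps $x\mapsto\langle\mu,x\rangle$ and $\delta_z\mapsto u(z)-u(0)$ factor the identity of $E$ through $\mathcal F(\mathbb R^3)$, each with norm at most $1+\varepsilon$.

**Corollary 4.**

*(a) For $n\ge3$, neither $\mathcal F(\mathbb R^n)$ nor $C^1(\mathbb T^n)^*$ has finite cotype. Every finite metric space embeds into the Wasserstein space $\mathcal P_1(\mathbb R^3)$ with distortion arbitrarily close to $1$.*

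*(b) $\mathrm{Lip}_0(M)\simeq\mathrm{Lip}_0(\mathbb R^3)$ for every separable metric space $M$ containing a bi-Lipschitz copy of $[0,1]^3$. This includes every separable Banach space of dimension at least $3$.*

*(c) $\mathrm{Lip}_0(\mathbb R^3)$ contains a complemented copy of the dual of every separable Banach space. In particular, it fails the approximation property.*

We do not determine the cotype of $\mathcal F(\mathbb R^2)$, nor whether $\mathrm{Lip}_0(\mathbb R^2)\simeq\mathrm{Lip}_0(\mathbb R^3)$.

The two proofs are independent. The first uses compact commutators with multiplication operators, a tool familiar from Bourgain's work [B1]. The second uses orthogonality of martingale differences, as in quantitative differentiation. As in [ANN], the third dimension serves to avoid crossings.

## 2. Proof of Theorem 1

Scalars are complex in this section, and $B_Y$ denotes the unit ball of $Y$.

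### 2.1. The target space

Put $N=r(\mathcal S)$. Let $\sigma=(\sigma_1,\dots,\sigma_N)$ be a basis of the span of the senior parts of $\mathcal S$, and let $Q$ be its symbol. Then $Q(\eta)=0$ only for $\eta=0$. Let $Y\subset C(\mathbb T^m;\mathbb C^N)$ be the direct sum of $C^\sigma$ and the constant functions.

**Lemma 5.** *$C^{\mathcal S}$ is isomorphic to a quotient of $Y$. For each trigonometric polynomial $\chi$ there is a compact operator $C_\chi:Y\to C(\mathbb T^m;\mathbb C^N)$ such that $\chi F+C_\chi F\in Y$ for all $F\in Y$.*

*Proof.* Let $a'$ be the pattern of $\mathcal S$, and suppose $a'\cdot\beta<1$. The function
$$(2\pi i\eta)^\beta\,\overline{Q(\eta)}/|Q(\eta)|^2$$
is smooth away from $0$. It is homogeneous of negative degree $a'\cdot\beta-1$ under the dilations $\eta_i\mapsto t^{a_i'}\eta_i$. In a smooth dyadic decomposition adapted to these dilations, its $j$th piece is the Fourier transform of a function of $L^1$ norm $O(2^{j(a'\cdot\beta-1)})$.

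Periodize and sum the pieces that meet $\mathbb Z^m\setminus\{0\}$. This gives $k_\beta\in L^1(\mathbb T^m;\mathbb C^N)$ with $\partial^\beta f=k_\beta*\sigma f$ for trigonometric polynomials $f$ of mean zero. Hence $\sigma f\mapsto\partial^\beta f$ is compact in the uniform norm.

By the Leibniz rule, $C_\chi(\sigma f)=\sigma(\chi f)-\chi\sigma f$ is compact. On constants put $C_\chi c=-\chi c$. This proves the second assertion.

The map $\sigma f\mapsto\mathcal Sf$ is an isomorphic embedding plus a compact operator, so it has closed range. Its range contains $\mathcal Se_\eta$ for all $\eta\ne0$. Mapping the constants onto $\mathbb C\,\mathcal S1$ gives a surjection $Y\to C^{\mathcal S}$. ∎

### 2.2. A matrix kernel

By Lemma 5 there is an isomorphic embedding $\jmath:\mathcal F^{\mathcal T}\to Y^*$. Define a bounded operator $R:Y\to L^\infty(\mathbb T^n;\mathbb C^J)$ by $\int g\cdot RF=\langle\jmath g,F\rangle$.

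The functional given by $g=\omega e_{-\xi}$ vanishes on $C^{\mathcal T}$ if $\omega\cdot P(\xi)=0$. It has norm one if $\omega=\overline{P(\xi)}/|P(\xi)|$. So there is $\delta>0$ such that
$$\widehat{RF}(\xi)\in\mathbb CP(\xi)\quad(F\in Y),\qquad
\sup_{F\in B_Y}|\widehat{RF}(\xi)|>\delta\quad\text{if }P(\xi)\ne0.\tag{1}$$

Since $L^\infty$ is injective, $R$ extends boundedly to $C(\mathbb T^m;\mathbb C^N)$. There are then a finite positive measure $\rho$ on $\mathbb T^n\times\mathbb T^m$ and a bounded Borel $J\times N$ matrix function $A$ with
$$\int\psi\,RF\,dx=\int\psi(x)A(x,y)F(y)\,d\rho(x,y)\tag{2}$$
for continuous $\psi$ and $F$.

To see this, consider a scalar entry $R_0$ of $R$ and finitely many continuous functions $F_i$. For almost every $x$,
$$\Big|\sum c_iR_0F_i(x)\Big|\le\|R_0\|\,\Big\|\sum c_iF_i\Big\|_\infty$$
holds for all scalars $c_i$ simultaneously. Thus $\sum\psi_i\otimes F_i\mapsto\sum\int\psi_iR_0F_i$ is bounded in the uniform norm on the product. The Riesz and Radon–Nikodym theorems give (2).

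### 2.3. Proof of (a)

Fix $v\in\mathbb R^n$ with $\Pi(v)\ne0$. Let $p_v$ be the orthogonal projection of $\mathbb C^J$ with kernel $\mathbb C\Pi(v)$. For $t\in\mathbb N$, let $\xi_t\in\mathbb Z^n$ be a nearest lattice point to $(t^{a_i}v_i)_i$. Then $|\xi_t|\to\infty$, and $t^{-1}P(\xi_t+\zeta)\to\Pi(v)$ for every fixed $\zeta$.

We claim that for every $h\in L^1(\rho)$,
$$\sup_{F\in B_Y}\Big|\int h(x,y)\,e_{-\xi_t}(x)\,p_vA(x,y)F(y)\,d\rho\Big|\longrightarrow0.\tag{3}$$
By density it suffices to take $h=e_{-\zeta}(x)\chi(y)$, with $\chi$ a trigonometric polynomial. By (2), the integral then equals
$$p_v\,[R(\chi F+C_\chi F)]^\wedge(\xi_t+\zeta)-p_v\,[RC_\chi F]^\wedge(\xi_t+\zeta).$$
By (1), the first Fourier coefficient is a bounded vector on the line $\mathbb CP(\xi_t+\zeta)$, and these lines converge to $\ker p_v$. The second tends to zero uniformly in $F$ by the Riemann–Lebesgue lemma, because $RC_\chi(B_Y)$ is relatively compact in $L^1$. This proves (3).

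For large $t$ choose $F_t\in B_Y$ with $|\widehat{RF_t}(\xi_t)|\ge\delta$. Along a subsequence, $e_{-\xi_t}(x)F_t(y)$ converges weak* in $L^\infty(\rho;\mathbb C^N)$ to some $b_v$. By (2) and (3),
$$\Big|\int Ab_v\,d\rho\Big|\ge\delta,\qquad p_vAb_v=0\quad\rho\text{-a.e.}\tag{4}$$
Hence $\Pi(v)\in\operatorname{ran}A(z)$ for all $z$ in a set of positive $\rho$-measure.

This holds for Lebesgue almost every $v$, and the condition is Borel in $(v,z)$. By Fubini's theorem there is a single $z$ such that $\Pi(v)\in\operatorname{ran}A(z)$ for a set of $v$ of positive measure. Since $\Pi$ is a polynomial, this inclusion holds for all $v$. The matrix $A(z)$ has $N$ columns, so $r(\mathcal T)\le N$. ∎

### 2.4. Proof of (b)

Now $Q$ is homogeneous of degree $l$ in the usual sense. We use the theorem of De Philippis and Rindler [DR, Theorem 1.1]:

> If a vector measure $\lambda$ satisfies $\sum_{|\alpha|=l}M_\alpha\partial^\alpha\lambda=0$ with constant matrices $M_\alpha$, then $d\lambda/d|\lambda|$ belongs to the wave cone $\bigcup_{|\eta|=1}\ker\sum M_\alpha\eta^\alpha$ at $|\lambda|^s$-almost every point.

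Here $s$ denotes the singular part with respect to Lebesgue measure. Complex systems are covered by taking real and imaginary parts.

**Lemma 6.** *Let $H$ be a $J\times N$ matrix with $\|H\|\le\sup\|A\|$ and $|HQ(\eta)|\ge\gamma>0$ for $|\eta|=1$. Let $\nu=f\,dy+\nu^s$ be a complex measure on $\mathbb T^m$, and put $\beta=\sup_{F\in B_Y}|\int HF\,d\nu|$. Then*
$$\|\nu^s\|+\|f\|_{L^{1,\infty}}\le C_\gamma\beta,$$
*with $C_\gamma$ independent of $H$ and $\nu$.*

*Proof.* By Hahn–Banach there is a matrix measure $\Theta$ with $\|\Theta\|\le C\beta$ such that $H\nu-\Theta$ annihilates $Y$. Thus
$$\hat\nu(\eta)HQ(\eta)=\hat\Theta(\eta)Q(\eta)\quad(\eta\in\mathbb Z^m),\qquad|\hat\nu(0)|\le C_\gamma\beta.$$
The first identity is a homogeneous differential system for the pair $(\nu,\Theta)$. Every element $(c,M)$ of its wave cone satisfies $cHQ(\eta)=MQ(\eta)$ for some unit $\eta$, so $|c|\le C_\gamma|M|$. The quoted theorem gives $\|\nu^s\|\le C_\gamma\|\Theta\|$.

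For $\eta\ne0$ we also have
$$\hat\nu(\eta)=\langle\hat\Theta(\eta)Q(\eta),HQ(\eta)\rangle/|HQ(\eta)|^2.$$
The multipliers acting on the entries of $\Theta$ are smooth and homogeneous of degree zero, with bounds uniform in $H$. They are therefore of weak type $(1,1)$. Apply this to mollifications of $\Theta$. The mollifications of $\nu$ converge to $f$ almost everywhere, so Fatou's lemma gives the bound for $f$. ∎

Fix $v$ as in §2.3. For $\gamma>0$ put
$$D_\gamma=\{z:\ |p_vA(z)Q(\eta)|\ge\gamma\text{ for all }|\eta|=1\}.$$
We show that **$b_v=0$ almost everywhere on $D_\gamma$.**

Let $0<\varepsilon<1$. Partition $D_\gamma$ into finitely many Borel sets $D$, on each of which $p_vA$ is within $\varepsilon$ of one of its values $H$. Fix such a $D$, and let $\lambda$ be the $y$-marginal of $\rho|_D$. Up to a $\lambda$-null set, partition $\mathbb T^m$ into a Lebesgue null set and sets $B_j$, $j\in\mathbb Z$, on which $\lambda$ is absolutely continuous with density in $(2^{j-1},2^j]$. Let $B$ be one of these sets, and put $D'=D\cap(\mathbb T^n\times B)$.

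Take $|h|\le\mathbf 1_{D'}$, and let $\nu_t$ be the $y$-marginal of $he_{-\xi_t}\rho$. Then $|\nu_t|\le\lambda|_B$. By (3), the quantity $\beta_t$ of Lemma 6 satisfies $\limsup\beta_t\le\varepsilon\rho(D')$.

If $B$ is Lebesgue null, then $\|\nu_t\|\le C_\gamma\beta_t$. If $B=B_j$, the density $f_t$ of $\nu_t$ is bounded by $2^j$, and
$$\|\nu_t\|\le\sqrt\varepsilon\,2^j|B|+2^j\big|\{|f_t|>\sqrt\varepsilon\,2^j\}\big|
\le2\sqrt\varepsilon\,\rho(D')+C_\gamma\varepsilon^{-1/2}\beta_t.$$
In both cases
$$\Big|\int hb_v\,d\rho\Big|=\lim\Big|\int F_t\,d\nu_t\Big|\le C_\gamma'\sqrt\varepsilon\,\rho(D').$$
Choose $h$ to cancel the phase of a coordinate of $b_v$. Sum over coordinates and over all the sets $D'$, and let $\varepsilon\to0$. This proves the assertion.

Together with (4), it shows that for almost every $v$ there is a set of $z$ of positive measure on which
$$\Pi(v)\in\operatorname{ran}A(z)\qquad\text{and}\qquad\min_{|\eta|=1}|p_vA(z)Q(\eta)|=0.$$
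By Fubini, a single matrix $A_0=A(z)$ satisfies both conditions for all $v$ in a set $V$ of positive measure. As before, $\operatorname{rank}A_0\ge r(\mathcal T)=N$, so $A_0$ is injective. Therefore
$$\{[\Pi(v)]:v\in V\}\subset\{[A_0Q(\eta)]:|\eta|=1\}.$$
The right side is a semialgebraic set of dimension $d(\mathcal S)$. The map $[\Pi]$ has maximal rank almost everywhere, so by the rank theorem the left side has Hausdorff dimension at least $d(\mathcal T)$. Hence $d(\mathcal T)\le d(\mathcal S)$. ∎

### 2.5. Proof of Corollary 2

Real statements follow from complex ones by complexification.

(a) The space $C^k(\mathbb T^n)$ is generated by all monomials of order at most $k$. This collection is elliptic, and $[\Pi]$ is the Veronese map. So
$$r=\binom{n+k-1}{k},\qquad d=n-1.$$
Apply Theorem 1 in both directions. Part (a) shows that the two values of $r$ agree, and part (b) then gives $n=m$. Since $n\ge2$, $r$ is strictly increasing in $k$, so $k=l$.

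For cubes, note that $C^k([0,1]^n)$ and $C^k(\mathbb T^n)$ are quotients of each other. In one direction, restrict to a small cube. In the other, fix $\chi\in C_c^\infty(\mathbb R^n)$ with $\sum_{j\in\mathbb Z^n}\chi(\cdot+j)=1$, and apply the periodization $f\mapsto\sum_j(\chi f)(\cdot+j)$ to functions on a large cube.

(b) The same periodization is a weak* continuous surjection of $\mathrm{Lip}_0(\mathbb R^n)$ onto $\mathrm{Lip}(\mathbb T^n)$ modulo constants. Hence $\mathcal F(\mathbb T^n)$ embeds into $\mathcal F(\mathbb R^n)$. By Kaufmann [Ka], $\mathcal F(\mathbb R^m)\simeq\mathcal F([0,1]^m)$, and this space embeds into $\mathcal F(\mathbb T^m)$.

By mollification, $C^1$ functions norm the free space of a torus, and the nonconstant Fourier coefficient functionals span a dense subspace of it. So this free space is isomorphic to $\mathcal F^\nabla\subset(C^\nabla)^*$. Since $r(\nabla)$ is the dimension of the torus, Theorem 1(a) gives $n\le m$. The converse is clear. ∎

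## 3. Proof of Theorem 3

Scalars are now real. Fix $E\neq\{0\}$ and a Euclidean norm $|\cdot|\ge\|\cdot\|$ on $E$.

We first solve the problem on the product of a real line and two finite sets, for functions obeying certain constraints. We then replace the finite sets by real lines, one at a time. Each replacement trades constraints for a quadratic error term, and an amplification lemma removes that term.

### 3.1. Devices

An *axis* is either $\mathbb R$ (a *real* axis) or a set $\Sigma^m$ of words over a finite alphabet (a *symbolic* axis). Let $\Omega$ be a product of three axes, at least one of them real. All functions on $\Omega$ are assumed Lipschitz in the real variables. Write $L_j(U)$ for the Lipschitz constant in the $j$th variable, and put
$$L(U)=\max_jL_j(U),\qquad L^+(U)=\sum_jL_j(U),$$
where $j$ runs over the real axes.

A *constraint* is a pair $(\ell,r)$, where $\ell\subset\Omega$ is a line parallel to a symbolic axis $\Sigma^m$ and $0\le r\le m$. A function *satisfies* it if its restriction to $\ell$ depends only on the first $r$ letters of the varying word.

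An *$(\alpha,\beta)$-device* on $\Omega$ consists of a finite set $\mathcal C$ of constraints, a bounded map $u:\Omega\to E$, and a finitely supported $E^*$-valued measure $\mu$, such that:

- **(D1)** $u$ satisfies $\mathcal C$, $L^+(u)\le\alpha$, and $\mu(\phi\circ u)=\phi$ for all $\phi\in E^*$.
- **(D2)** $\|\mu(U)\|\le\beta L(U)$ for every scalar function $U$ satisfying $\mathcal C$.

Each real axis carries a finite set of rational *marked values*. These must include the corresponding coordinates of the atoms of $\mu$ and of the constraint lines.

Single out a real axis and write $\Omega=\mathbb R\times X$. Let $t_0<t_1<\cdots$ be its marked values. Choose finitely many *wires* $p\in X$, with marked real coordinates, and weights $w_p>0$. The associated *energy* is
$$\mathcal E(U)=\sum_pw_p\sum_i\frac{|U(t_{i+1},p)-U(t_i,p)|^2}{t_{i+1}-t_i}.$$
A *weak $(\alpha,\beta)$-device* satisfies (D1) and, in place of (D2),
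$$\|\mu(U)\|\le\beta L(U)+\mathcal E(U)^{1/2}\qquad\text{for all $U$ satisfying }\mathcal C.\tag{5}$$

Throughout, $0<\varepsilon<1$.

### 3.2. The initial device

**Lemma 7.** *There is a weak $(1,(1+\varepsilon)^2)$-device with one real axis and $\mathcal E(u)=0$.*

*Proof.* By Godefroy and Kalton [GK], the barycenter map $\mathcal F(E)\to E$ has a linear isometric right inverse. Approximate its values on a basis by finitely supported elements, and correct by an operator on $E$ close to the identity. This gives a finite set $M\subset E$ and an $E^*$-valued measure $\mu_0$ on $M$ with
$$\mu_0(\phi)=\phi\quad(\phi\in E^*),\qquad\|\mu_0(f)\|\le(1+\varepsilon)\operatorname{Lip}(f)\quad(f:M\to\mathbb R).$$

Let $\Omega=\mathbb R\times M\times M$, viewing $M$ as a set of one-letter words. For each ordered pair $a\ne b$ in $M$, choose an interval $[t_{ab},t'_{ab}]$ with rational endpoints and length between $\|a-b\|$ and $(1+\varepsilon)\|a-b\|$. Place these intervals at mutual distances greater than $\operatorname{diam}M$. The constraints are that
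$$U(t_{ab},a,\cdot)\quad\text{and}\quad U(t'_{ab},\cdot,b)\quad\text{are constant.}$$

Prescribe $u(t_{ab},a,\cdot)=a$ and $u(t'_{ab},\cdot,b)=b$. On the real line through $(y,z)\in M^2$, every prescribed value is $y$ or $z$, and the prescribed times are at least $\|y-z\|$ apart. Interpolate linearly and extend by constants. Then $L^+(u)\le1$, and $u(t,a,a)=a$ for all $t$.

Put $\mu(U)=\mu_0(f)$, where $f(a)=U(0,a,a)$. Take the points $(a,a)$ as wires, with a common weight $w$. Then (D1) holds and $\mathcal E(u)=0$.

If $U$ satisfies the constraints, then $U(t_{ab},a,a)=U(t_{ab},a,b)$ and $U(t'_{ab},a,b)=U(t'_{ab},b,b)$. By Cauchy–Schwarz along the two wires,
$$|f(a)-f(b)|\le(1+\varepsilon)\|a-b\|L(U)+Cw^{-1/2}\mathcal E(U)^{1/2},$$
with $C$ independent of $w$. For large $w$ this gives (5). ∎

### 3.3. Making a symbolic axis real

**Lemma 8.** *Given an $(\alpha,\beta)$-device with a symbolic axis, and $\eta>0$, there is a weak $(\alpha+\varepsilon,\beta)$-device with one more real axis and $\mathcal E(u)<\eta$.*

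*Proof.* Write $\Omega=\Sigma^m\times X$, with $\Sigma=\{0,\dots,D-1\}$. Let $\mathcal C_1$ be the constraints parallel to this axis, and $\mathcal C_2$ the others. We may assume that each line occurs in only one constraint.

Let $\Delta U$ be the finite vector of differences $U(a,p)-U(b,p)$, where $(\Sigma^m\times\{p\},r)\in\mathcal C_1$ and $a,b$ are lexicographically consecutive words with the same first $r$ letters. Then $U$ satisfies $\mathcal C_1$ exactly when $\Delta U=0$.

Restrict $\Delta$ to the functions satisfying $\mathcal C_2$, and choose a linear right inverse $G$ on its finite-dimensional range. Applying (D2) to $U-G\Delta U$ gives a constant $\Lambda$ such that
$$\|\mu(U)\|\le\beta L(U)+\Lambda\|\Delta U\|_\infty\qquad\text{for all $U$ satisfying }\mathcal C_2.\tag{6}$$

For a large integer $T$, identify the word $a$ with the integer $\sum_{i=1}^ma_iT^{2(m-i+1)}$. These integers are the marked values of the new real axis. Consecutive words that first differ at letter $i$ are at a distance between $\frac12T^{2(m-i+1)}$ and $T^{2(m-i+1)}$.

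Extend $u$ in the new variable by linear interpolation, and by constants beyond the ends. Its Lipschitz constant in this variable is $O(T^{-2})$, and the other constants do not increase.

Keep $\mu$ and $\mathcal C_2$. Replace each constraint $(\Sigma^m\times\{p\},r)\in\mathcal C_1$ by a wire $p$ of weight $T^{2(m-r)+1}$. On this wire, $u$ changes only across gaps with $i\le r$, where the weight divided by the gap length is at most $2/T$. Hence $\mathcal E(u)=O(1/T)$.

Across gaps with $i>r$ that ratio is at least $T$. Hence $\|\Delta U\|_\infty^2\le\mathcal E(U)/T$, and for large $T$, (6) implies (5). ∎

### 3.4. Amplification

**Lemma 9.** *Given a weak $(\alpha,\beta)$-device with $\mathcal E(u)<\varepsilon^4/8$, there is an $(\alpha+2\varepsilon,\beta+2\varepsilon)$-device with the same number of real axes.*

*Proof.* We may assume there is at least one wire. Write $\Omega=\mathbb R\times X$, with first coordinate $t$.

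**Step 1: normalization.** At the cost of replacing $\alpha$ by $\alpha+\varepsilon$, we arrange the following for some integer $q$.

- **(N1)** All marked values are multiples of $1/q$ in $(0,1)$, and $u=0$ whenever a real coordinate lies outside $(0,1)$.
- **(N2)** $u$ does not change when a real coordinate of $X$ moves from a marked value by at most $1/q$.
- **(N3)** $u$ is affine in $t$ on each $[i/q,(i+1)/q]$. Moreover $W:=\sum w_p\ge1$, and
$$\sum_pw_p\int_0^1|\partial_tu(t,p)|^2dt\le\varepsilon^4/4.$$
- **(N4)** $\mu$ annihilates affine functions of $t$. For $U$ satisfying $\mathcal C$,
$$\|\mu(U)\|\le\beta L(U)+\mathcal V(U)^{1/2},\qquad\mathcal V(U)=\sum_pw_p\operatorname{Var}U(\cdot,p).$$
Here $\operatorname{Var}$ is the variance of the $q$ difference quotients over the intervals $[i/q,(i+1)/q]\subset[0,1]$.

On each real axis of $X$, multiply $u$ by a slowly varying, compactly supported cutoff equal to $1$ at the marked values. Then precompose with a map of that axis which fixes each marked value, is constant near each, is the identity far away, and has Lipschitz constant close to $1$.

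In the variable $t$, replace $u$ by its linear interpolation between the marked values. Let it go linearly to zero over a very long interval of integer length on each side. These changes preserve $u$ at all points with marked real coordinates, and increase $L^+(u)$ by at most $\varepsilon$. Also $\sum_pw_p\int_{\mathbb R}|\partial_tu|^2<\varepsilon^4/8$.

Translate so that the support and the marked values lie in $t>0$. Replace $u$ by $u(|t|,p)$, and add the reflected constraints and marked values. Replace $\mu$ by $U\mapsto\mu(U^{\rm ev})$, where
$$U^{\rm ev}(t,p)=\tfrac12\big(U(t,p)+U(-t,p)\big).$$
If $U$ satisfies the new constraints, then $U^{\rm ev}$ satisfies the old ones, and $L(U^{\rm ev})\le L(U)$. Subtracting a linear function $s_pt$ on a wire does not change $U^{\rm ev}$ there. So, by convexity, $\mathcal E(U^{\rm ev})$ is at most the energy of $U-s_pt$ computed on any partition containing the new marked values, for any numbers $s_p$.

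Finally, apply $x\mapsto\frac12+x/T$ to every real axis, with $T$ a large integer. Divide $u$ by $T$, and multiply $\mu$ and the weights by $T$. This preserves (D1), the bound for $\mu$, and the energy of $u$. Take $q$ large and sufficiently divisible, and let $s_p$ be the mean slope of $U(\cdot,p)$ on $[0,1]$. Then (N1)–(N4) hold. In particular, $\mu$ annihilates $t-\frac12$ by symmetry, and constants by the inequality.

**Step 2: nested copies.** Let $K=\lceil W/\varepsilon^2\rceil\le2W/\varepsilon^2$. Form $\Omega'=\mathbb R\times X'$ by replacing each symbolic axis $\Sigma^m$ with $\Sigma^{mK}$.

For $p_1,\dots,p_K\in X$, define $[p_1,\dots,p_K]\in X'$ coordinatewise. On a symbolic axis it is concatenation. On a real axis it is $\sum_lq^{1-l}x_l$. For marked values $x_l$, this is the base $q$ expansion with digits $qx_l$.

A *cell of generation $k$*, $1\le k\le K$, is a tuple $c=(I,p_1,\dots,p_{k-1})$. Here the $p_l$ are wires, and $I=[t_I,t_I+h)\subset[0,1)$ is a $q$-adic interval of length $h=q^{1-k}$. Its *box* $B_c$ consists of the points $(t,p)$ such that $t\in I$ and $p$ begins with $p_1,\dots,p_{k-1}$. On a real axis, the latter means $x\in\sum_{l<k}q^{1-l}x_l+[0,h)$.

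Boxes of one generation are disjoint. The *children* of $c$ are the cells $(I',p_1,\dots,p_{k-1},p_k)$ with $I'\subset I$, and their boxes lie in $B_c$.

Let $\pi_c:B_c\to\Omega$ rescale each real coordinate to $[0,1)$ and read the $k$th block of each word. Put
$$u_c=h\,u\circ\pi_c\ \text{ on }B_c,\qquad u_c=0\ \text{ elsewhere}.$$
By (N1), $L_j(u_c)\le L_j(u)$. By (N2) and (N3), on the box of each child $u_c$ is an affine function of $t$ alone.

Define slopes $s(c)\in E$ recursively, with $s=0$ in generation one. Call $c$ *active* if $|s(c)|\le\varepsilon$. For a child $c'$ of $c$, put
$$s(c')=\begin{cases}s(c)+\partial_tu_c|_{B_{c'}}&\text{if $c$ is active,}\\ s(c)&\text{otherwise.}\end{cases}$$
Set
$$u'=\sum_{c\text{ active}}u_c.$$
On $B_c$, the terms of earlier generations sum to $s(c)t+\text{const}$.

Along a real axis of $X'$, at most one term has nonzero derivative at almost every point. The derivative in $t$ is $s(c)+\partial_tu_c$, where $c$ is the last active cell whose box contains the point. Hence $L^+(u')\le L^+(u)+\varepsilon\le\alpha+2\varepsilon$.

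Choose $t$ uniformly in $[0,1)$, and independently choose wires $p_1,\dots,p_K$, each with law $w/W$. These determine cells $c_1,\dots,c_K$. Since $\int_0^1\partial_tu(t,p)\,dt=0$, the sequence $s(c_k)$ is a martingale. By (N3),
$$\mathbb E|s(c_k)|^2\le K\varepsilon^4/(4W)\le\varepsilon^2/2.$$
Therefore, for every $k$,
$$\mathbb P(c_k\text{ is active})\ge\tfrac12.\tag{7}$$

**Step 3: the measure.** Also choose $k$ uniformly and independently in $\{1,\dots,K\}$. Write $\omega=(k,t,p_1,\dots,p_K)$, and let $I$ be the interval of $c_k$, of length $h$. Define $\Phi_\omega:\Omega\to\Omega'$ by
$$\Phi_\omega(\tau,p)=\big(t_I+h\tau,\ [p_1,\dots,p_{k-1},p,p_{k+1},\dots,p_K]\big).$$
For $U$ on $\Omega'$, put $U_\omega=h^{-1}U\circ\Phi_\omega$. Then $L(U_\omega)\le L(U)$. Define
$$\mu'(U)=\mathbb E\big[\mu(U_\omega)\,\big|\,c_k\text{ is active}\big].$$
This is a finitely supported measure whose atoms have rational real coordinates.

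Let $z=(\tau,p)$ have marked real coordinates. Then $\Phi_\omega z\in B_{c_k}$. The point $\pi_{c_k}\Phi_\omega z$ differs from $z$ only in the real coordinates of $X$, and by less than $1/q$. So $u_{c_k}(\Phi_\omega z)=hu(z)$ by (N2). All terms of later generations vanish at $\Phi_\omega z$ by (N1), because its first coordinate is a multiple of $q^{-k}$. Thus, if $c_k$ is active,
$$u'_\omega(z)=u(z)+s(c_k)\tau+\text{const}.$$
By (N4), $\mu'(\phi\circ u')=\phi$.

**Step 4: the constraints.** Let $(\ell,r)\in\mathcal C$ be parallel to the axis $\Sigma^m$. For each $\omega$, let $\ell'$ be the line parallel to the corresponding axis $\Sigma^{mK}$ that contains $\Phi_\omega(\ell)$. Impose the constraint $(\ell',(k-1)m+r)$. This defines a finite set $\mathcal C'$. If $U$ satisfies $\mathcal C'$, then every $U_\omega$ satisfies $\mathcal C$.

Each $u_c$ satisfies this new constraint on $\ell'$:

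- Terms of generation less than $k$ depend only on the first $(k-1)m$ letters.
- Terms of generation greater than $k$ vanish on $\ell'$, as in Step 3.
- For $c$ of generation $k$, membership in $B_c$ depends only on the first $(k-1)m$ letters. On $\ell'\cap B_c$, by (N2), $u_c$ equals $h\,u|_\ell$ evaluated at the $k$th block. This depends only on the first $r$ letters of that block.

So $u'$ satisfies $\mathcal C'$, and (D1) is proved.

**Step 5: the estimate.** Let $U$ satisfy $\mathcal C'$. By (N4) and (7),
$$\|\mu'(U)\|\le\beta L(U)+\big(2\,\mathbb E\mathcal V(U_\omega)\big)^{1/2}.$$
The function $U_\omega$ does not depend on $p_k$. Hence
$$\mathbb E\mathcal V(U_\omega)=W\,\mathbb E\operatorname{Var}U_\omega(\cdot,p_k).$$

Fix $p_1,\dots,p_K$, and put $g(t)=\partial_tU(t,[p_1,\dots,p_K])$. Let $g_j$ be the conditional expectation of $g$ on the $q$-adic intervals of length $q^{-j}$. For fixed $k$, the average of $\operatorname{Var}U_\omega(\cdot,p_k)$ over $t$ is exactly $\|g_k-g_{k-1}\|_{L^2[0,1]}^2$. By orthogonality,
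$$\mathbb E\mathcal V(U_\omega)=\frac WK\,\mathbb E\sum_{k=1}^K\|g_k-g_{k-1}\|_2^2\le\frac WK\,L(U)^2\le\varepsilon^2L(U)^2.$$
Thus $\|\mu'(U)\|\le(\beta+2\varepsilon)L(U)$, which is (D2). ∎

### 3.5. Conclusion

Start with Lemma 7, and apply Lemmas 9, 8, 9, 8, 9 in this order, taking $\eta=\varepsilon^4/8$ in Lemma 8. The result is a $(1+8\varepsilon,(1+\varepsilon)^2+6\varepsilon)$-device on $\mathbb R^3$.

It has no constraints, since there are no symbolic axes. Its map $u$ is compactly supported by the last construction. Finally, $\operatorname{Lip}(u)\le L^+(u)$ and $L(U)\le\operatorname{Lip}(U)$. Since $\varepsilon$ is arbitrary, Theorem 3 follows. ∎

## 4. Proof of Corollary 4

(a) Apply Theorem 3 to $E=\ell_\infty^N$. It shows that $\mathcal F(\mathbb R^3)$ has no finite cotype. For $n\geq3$, this space embeds into $\mathcal F(\mathbb R^n)$ and, by §2.5, into $C^1(\mathbb T^n)^*$.

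A finite metric space is isometric to a subset $M$ of some $\ell_\infty^N$. The signed measures $\nu_x=\langle\mu,x\rangle$, $x\in M$, have mass zero and are supported on one finite set. Let $\lambda$ be the uniform probability on that set. For small $s>0$, every $\lambda+s\nu_x$ is a probability measure. By Kantorovich duality,
$$W_1(\lambda+s\nu_x,\lambda+s\nu_y)=s\|\nu_x-\nu_y\|_{\mathcal F(\mathbb R^3)}.$$
So $x\mapsto\lambda+s\nu_x$ has distortion at most $(1+\varepsilon)^2$.

(b), (c) Let $(G_i)$ be a sequence of finite-dimensional spaces that is dense in each Banach–Mazur compactum, with every term repeated infinitely often. Put $Z=(\sum G_i)_{\ell_\infty}$. Then $Z\simeq\ell_\infty(Z)$, and every countable $\ell_\infty$-sum of finite-dimensional spaces is isomorphic to a complemented subspace of $Z$.

As Johnson [Jo] showed, $Z$ contains a complemented copy of $X^*$ for every separable $X$. Indeed, take increasing finite-dimensional subspaces $X_i$ with dense union. The restriction map $X^*\to(\sum X_i^*)_{\ell_\infty}$ has a bounded left inverse, given by pointwise limits along a free ultrafilter. In particular, $\mathrm{Lip}_0(M)=\mathcal F(M)^*$ is isomorphic to a complemented subspace of $Z$.

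Conversely, take $(u_i,\mu_i)$ from Theorem 3 with $E=G_i^*$ and $\varepsilon=1$. Rescale and translate these pairs so that they are supported in disjoint subcubes of $(0,1)^3$. The operator
$$Z\to\mathrm{Lip}_0([0,1]^3),\qquad(\phi_i)\mapsto\sum_i\phi_i\circ u_i,$$
is bounded, because the supports are disjoint. It has the bounded left inverse $U\mapsto(\mu_i(U))_i$. The cube is an absolute Lipschitz retract, so $Z$ is isomorphic to a complemented subspace of $\mathrm{Lip}_0(M)$.

Pełczyński's decomposition method now gives $\mathrm{Lip}_0(M)\simeq Z$. This proves (b) and the first assertion of (c). The second follows from Enflo's separable reflexive space without the approximation property [En]. ∎
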